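\documentclass[12pt]{article}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Mat}{\mathrm{Mat}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{One relation for the Burau representation of $B_\infty$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent In 1991, Moody proved that the Burau representation is not faithful, and the problem of describing its kernel has been open since. His method produces commutators of twists about arcs that intersect geometrically but not homologically. We prove that, in the braid group on infinitely many strands, such commutators generate the kernel up to an abelian quotient, and that they all follow from one relation. More precisely, there is a braid $\kappa$ such that a braid has trivial Burau matrix if and only if it commutes, modulo $\kappa$, with every commutator of pure braids.

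\medskip
\noindent\textbf{Keywords:} braid group, Burau representation, normal generation

\smallskip
\noindent\textbf{Mathematics Subject Classification 2020:} 20F36, 20F05, 20C99
\end{abstract}

\section{Introduction}

Let $B_n$ be the braid group with generators $\sigma_1,\dots,\sigma_{n-1}$, and put $\Lambda:=\Z[t,t^{-1}]$. The \emph{Burau representation} $\beta_n:B_n\to\GL(n,\Lambda)$ is defined by
\[
\sigma_i\mapsto I_{i-1}\oplus\begin{pmatrix}1-t&t\\1&0\end{pmatrix}\oplus I_{n-i-1}.
\]
These maps fit together to a representation $\beta$ of the union $B:=B_\infty$ of the groups $B_n$. Denote its kernel by $K$, so that $\ker\beta_n=K\cap B_n$, and denote by $P\subset B$ the group of pure braids.

One may try to describe the image of $\beta$ by equations or by relations. In 1974, Birman \cite[Research Problem 14]{Bir} asked for the first kind of description. In 1984, Squier \cite{Sq} found an invariant Hermitian form, and in 2021, Salter \cite{Sa} proposed a unitary group as the answer. Lee showed that this proposal fails for $n=3$ \cite{Lee3}, and for $n=4$ provided that $\beta_4$ is faithful \cite{Lee4}.

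This paper is about the second kind of description, that is, about the kernel. By the work of Moody \cite{Mo}, Long and Paton \cite{LP}, and Bigelow \cite{Big}, $\ker\beta_n$ is nontrivial for $n\ge5$. Church and Farb \cite{CF} proved that it is not finitely generated for $n\ge6$. The problem of describing it and finding natural generators appears in the lists of Morita \cite[Problem 6.24]{Mor} and Margalit \cite[Problem 3.2]{Ma}. In 2026, Bharathram, Birman and Brendle \cite{BBB} announced the faithfulness of $\beta_4$, and they record the description of the kernel in general as wide open. There are answers for certain specializations. Cooper and Long \cite{CL} gave a presentation for the image of $\beta_4$ modulo $2$, and Brendle, Margalit and Putman \cite{BMP} found generators for the kernel at $t=-1$. For $\beta$ itself, we know of no earlier result that limits how far the kernel can exceed what Moody's method produces.

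That method takes two arcs in the punctured disk whose intersection number with coefficients in $\Lambda$ vanishes, and forms the commutator of the twists about them. We use it in the following form. A \emph{Moody commutator} is a braid
\[
[\,g\sigma_2g^{-1},\ \sigma_2\sigma_1\sigma_2^{-1}\,],\qquad\text{where } g\in\langle\sigma_3,\sigma_4,\dots\rangle\text{ and }\beta(g)_{33}=0.
\]
Let $M$ be the normal closure in $B$ of all Moody commutators. We have $M\subset K\subset[P,P]$ (Lemma \ref{lem:MK}).

\begin{theorem}\label{thm:main}
\leavevmode
\begin{description}
\item[(a)] A braid lies in $K$ if and only if it commutes modulo $M$ with every element of $[P,P]$. The group $K/M$ is the center of $[P,P]/M$, and it is the second center of $P/M$.
\item[(b)] The group $M$ is the normal closure in $B$ of a single braid $\kappa$.
\end{description}
\end{theorem}

Thus the Burau image is obtained from $B$ by adding one relation and then dividing by the center of the image of $[P,P]$. In particular, every commutator of two elements of $K$ is a product of conjugates of $\kappa^{\pm1}$. The group $\beta(P)$ has trivial center, so the following corollary characterizes the Burau image by a universal property.

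\begin{corollary}\label{cor:main}
Let $\varphi$ be a homomorphism from $B$ to any group, and suppose that $\varphi(P)$ has trivial center. Then $\varphi$ factors through $\beta$ if and only if $\varphi(\kappa)=1$.
\end{corollary}

The theorem leaves three things open. We do not compute the abelian group $K/M$, and we do not write down $\kappa$. Moreover, normal closures are taken in $B$, so that an identity between braids on $n$ strands may need further strands for its derivation.

Part (a) has a short geometric proof, and most of the paper is devoted to (b). The key idea is to regard a braid as a \emph{circuit}, in which all but a few strands enter with the value zero and are thrown away at the end. Burau matrices are unitary, but the corner matrices of circuits need not be. After a scalar $\lambda$ is inverted, they include many elementary matrices (Lemma \ref{lem:exist}). Moreover, each identity between these matrices can be lifted to circuits at the cost of one element of $K$ (Lemma \ref{lem:unique}). This lets us use methods for the finite presentation of linear groups. We finally get rid of $\lambda$ by comparing two choices of it, in the spirit of Quillen patching.

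The paper is arranged as follows. Section 2 fixes the notation, and Section 3 proves part (a). Section 4 contains two lemmas on the Hurwitz action, which Section 5 applies to circuits. In Section 6, we treat the circuits whose corner entry is zero. In Section 7, we complete the proof of Theorem \ref{thm:main}.

\section{Moody Commutators}

Put $u:=1-t$, and let a bar denote the involution $t\mapsto t^{-1}$. We write $[x,y]=xyx^{-1}y^{-1}$. Matrices act on columns, so the rightmost factor of a braid acts first. Put
\begin{gather*}
B_{>n}:=\langle\sigma_i: i>n\rangle,\qquad
A_{ij}:=\sigma_{j-1}\cdots\sigma_{i+1}\sigma_i^2\sigma_{i+1}^{-1}\cdots\sigma_{j-1}^{-1},\\
J_j:=\sigma_{j-1}\cdots\sigma_1\sigma_1\cdots\sigma_{j-1}=A_{1j}\cdots A_{j-1,j}.
\end{gather*}
The braids $A_{ij}$ generate $P$, and $J_j$ commutes with $B_{j-1}$. We denote the shift $\sigma_i\mapsto\sigma_{i+1}$ by $g\mapsto1\otimes g$, and its $k$th iterate by $g\mapsto 1_k\otimes g$. Every braid is conjugate to its shift.

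Let $X$ be a free $\Lambda$-module of finite rank $r$, with a chosen basis. A \emph{word} is a finite sequence $w=(w_1,\dots,w_n)$ of \emph{letters} $w_i\in X$, and $|w|=n$ is its length. Juxtaposition of words means concatenation. The group $B_n$ acts on words of length $n$ through $\beta_n$. On two adjacent letters, this \emph{Hurwitz action} is
\begin{equation}\label{eq:move}
\sigma(x,y)=(ux+ty,\ x),\qquad \sigma^{-1}(x,y)=(y,\ t^{-1}(x-uy)).
\end{equation}
We say that the unchanged letter passes \emph{over} the other one, and we write $w\sim w'$ for words in the same orbit. Define
\[
\partial w:=\sum_i t^{i-1}w_i,\qquad
Q(w):=\sum_i w_i\otimes\overline{w_i}+u\sum_{i<j}t^{i-j}\,w_i\otimes\overline{w_j},
\]
where $x\otimes\overline y$ is the $r\times r$ matrix $(x_a\overline{y_b})$. Let $H$ be the group of triples in $\Z\times X\times\Mat_r(\Lambda)$ with the product
\[
(n,p,Q)(n',p',Q'):=\bigl(n+n',\ p+t^np',\ Q+Q'+ut^{-n}\,p\otimes\overline{p'}\bigr).
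\]
The map $w\mapsto(|w|,\partial w,Q(w))\in H$ is multiplicative. It is constant on orbits, as one checks on two letters using $\overline u=-t^{-1}u$. Taking $r=2$, we see that Burau matrices preserve the following version of Squier's form:
\[
\langle x,y\rangle:=\sum_ix_i\overline{y_i}+u\sum_{i<j}t^{i-j}x_i\overline{y_j}.
\]

It is convenient to have two spare strands, numbered $-1$ and $0$, with generators $\sigma_{-1}$ and $\sigma_0$. The double shift is an isomorphism from the enlarged group onto $B$. The preimage of a normal subgroup $N$ of $B$ meets $B$ in $N$, and we denote this preimage by $N$ as well. Put
\[
\tau:=\sigma_0\sigma_{-1}\sigma_0^{-1}=\sigma_{-1}^{-1}\sigma_0\sigma_{-1},\qquad
\gamma:=\sigma_0\sigma_1\sigma_0^{-1}=\sigma_1^{-1}\sigma_0\sigma_1 .
\]
Then $\tau$ commutes with $\gamma$, and both $\tau$ and $\sigma_0$ commute with $B_{>1}$. In this numbering, the Moody commutators are
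\[
[\,g\sigma_0g^{-1},\tau\,],\qquad g\in B,\quad \beta(g)_{11}=0.
\]

\begin{lemma}\label{lem:MK}
We have $M\subset K\subset[P,P]$.
\end{lemma}

\begin{proof}
Let $e_i$ be the standard basis and $e_i^*$ the dual basis. By \eqref{eq:move},
\begin{align*}
\beta(g\sigma_0g^{-1})-1&=\bigl(-te_0+\beta(g)e_1\bigr)\bigl(e_0^*-e_1^*\beta(g)^{-1}\bigr),\\
\beta(\tau)-1&=(-te_{-1}+ue_0+e_1)(e_{-1}^*-e_1^*).
\end{align*}
Both products of these matrices vanish if $\beta(g)_{11}=0$ and $\beta(g^{-1})_{11}=u$. The first condition implies the second, because $\partial(\beta(g)e_1)=1$ gives
\[
\beta(g^{-1})_{11}=\langle\beta(g)^{-1}e_1,e_1\rangle=\langle e_1,\beta(g)e_1\rangle=t\,\overline{\beta(g)_{11}}+u.
\]
Hence $M\subset K$. Modulo $u$, the map $\beta$ is the permutation representation, so $K\subset P$. Finally,
\begin{equation}\label{eq:link}
\beta(A_{ij})\equiv1-uL_{ij}\pmod{u^2},\qquad L_{ij}:=(e_i-e_j)(e_i^*-e_j^*).
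\end{equation}
The matrices $L_{ij}$ are linearly independent, so $K\subset[P,P]$.
\end{proof}

\section{The Kernel as a Center}

In this section, we compute in $B/M$. Denote by $Z$ the center of $P/M$.

\begin{lemma}\label{lem:disjoint}
Let $k\in K$.
\begin{description}
\item[(a)] If $s$ and $s'$ are half twists about disjoint arcs, then $ksk^{-1}$ commutes with $s'$.
\item[(b)] If $g\in B_j$, then $kgk^{-1}$ commutes with $B_{>j}$ and with $J_{j+1}$.
\end{description}
\end{lemma}

\begin{proof}
(a) Since $K$ is normal, we may assume that $(s,s')=(\sigma_3,\sigma_1)$. Take
\[
x\in\{\sigma_2^{-1}\sigma_1^{-1},\ \sigma_3^{-1}\sigma_2^{-1}\sigma_1^{-1}\},\qquad y\in\{1,\ \sigma_1^{-1}\}.
\]
The vector $\beta(x)e_1$ is a multiple of $e_3$ or $e_4$, so $\beta(ykx)_{11}=0$. Hence $k(x\sigma_0x^{-1})k^{-1}$ commutes with $y^{-1}\tau y$. If two elements $p,q$ satisfy the braid relation, then $q$ lies in the group generated by $p$ and $q^{\pm1}pq^{\mp1}$, for either sign. Therefore $\sigma_3$ lies in the group generated by the two elements $x\sigma_0x^{-1}$, and $\sigma_1$ lies in the group generated by the two elements $y^{-1}\tau y$.

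(b) The first assertion follows from (a). For large $p$, the braid
\[
J_p=\sigma_{p-1}\cdots\sigma_{j+1}\,J_{j+1}\,\sigma_{j+1}\cdots\sigma_{p-1}
\]
commutes with both $k$ and $g$, which gives the second.
\end{proof}

\begin{lemma}\label{lem:far}
If $k\in K\cap B_m$, then $k$ commutes modulo $Z$ with $A_{1,m+1},\dots,A_{m,m+1}$.
\end{lemma}

\begin{proof}
It suffices to treat the products $A_{1,m+1}\cdots A_{j,m+1}$. For $j=m$, this product is $J_{m+1}$, which commutes with $k$. Let $1\le j<m$, and put
\[
\eta:=\sigma_m\cdots\sigma_{j+1},\quad J:=J_{j+1},\quad Y:=\sigma_{j+1}\cdots\sigma_m\sigma_m\cdots\sigma_{j+1},\quad l:=\eta^{-1}k\eta.
\]
The product in question is $\eta J\eta^{-1}$. Since $l$ commutes with $\eta^{-1}J_{m+1}\eta=JY$, we have
\[
z:=J^{-1}\,(lJl^{-1})=Y\,(lYl^{-1})^{-1}.
\]
We must show that $z\in Z$.

By the first expression and Lemma \ref{lem:disjoint}(b), $z$ commutes with $B_{>j+1}$ and $J_{j+2}$. By the second expression and Lemma \ref{lem:disjoint}(a), it commutes with $B_j$ and with the half twist $\sigma_{m+1}\cdots\sigma_{j+1}\sigma_j\sigma_{j+1}^{-1}\cdots\sigma_{m+1}^{-1}$. Hence it commutes with $\sigma':=\sigma_{j+1}\sigma_j\sigma_{j+1}^{-1}$. As $J_{j+2}=\sigma'J_j\sigma'\sigma_{j+1}^2$, it also commutes with $\sigma_{j+1}^2$. Now conjugation by $\sigma_1\cdots\sigma_j$ carries $\langle B_j,\sigma',\sigma_{j+1}^2,B_{>j+1}\rangle$ onto $\langle\sigma_1^2,B_{>1}\rangle$. The latter group is the stabilizer of the first strand, and it contains $P$.
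\end{proof}

\begin{theorem}\label{thm:center}
We have $[[K,P],P]\subset M$, and Theorem \ref{thm:main}(a) holds.
\end{theorem}

\begin{proof}
The group $P$ is generated by the conjugates of $\sigma_1^2$. For the first assertion, it therefore suffices to show that $z:=[k,\sigma_1^2]$ lies in $Z$ for every $k\in K$. Choose $m\ge3$ with $k\in B_m$, and let $F$ be the free group on $A_{1,m+1},\dots,A_{m,m+1}$.

By Lemma \ref{lem:far}, we have $kxk^{-1}=x\psi(x)$ for $x\in F$, where $\psi:F\to Z$ is a homomorphism. The braid $\sigma_1^2$ normalizes $F$, and it acts trivially on the abelianization of $F$ and on $Z$. Hence the actions of $k$ and $\sigma_1^2$ on $FZ$ commute, that is, $z$ centralizes $F$. By Lemma \ref{lem:disjoint}, $z$ also centralizes $B_{>2}$. Thus it commutes with every $A_{ij}$ other than $A_{12}$. Finally, $z$ commutes with the full twist $J_2\cdots J_m$ of $B_m$, in which $A_{12}$ occurs exactly once. So $z\in Z$.

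The three subgroups lemma now gives $[K,[P,P]]\subset M$. All the remaining assertions follow once we know that $\beta([P,P])$ has trivial centralizer in $\beta(B)$. Suppose that $b\in B_m$ and that $\beta(b)\ne1$ lies in this centralizer. Write $\beta(b)=1+u^nC$ with $n\ge0$ and $C\not\equiv0\pmod u$. Let $i\le m$, $p=m+1$ and $q=m+2$. By \eqref{eq:link}, we have $\beta([A_{ip},A_{pq}])=1+u^2C'$, where
\[
C'e_q\equiv(L_{ip}L_{pq}-L_{pq}L_{ip})e_q=e_i-e_p\pmod u.
\]
Since $C$ commutes with $C'$ and kills $e_p$ and $e_q$, we get $Ce_i\equiv0\pmod u$ for every $i\le m$. This is a contradiction.
\end{proof}

\section{Two Lemmas on the Hurwitz Action}

The \emph{residue} of a letter is its class in $X/uX\cong\Z^r$. The moves \eqref{eq:move} permute the residues of a word and preserve the submodule spanned by its letters. We write $x^n$ for the word consisting of $n$ copies of the letter $x$. The two lemmas of this section are modelled on the Conway--Parker theorem for finite groups; see \cite[Appendix]{FV}.

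\begin{lemma}\label{lem:extract}
Let $w$ be a word spanning $X$. Let $z$ be a word whose nonzero residues occur in $w$, counted with multiplicity, and suppose that the remaining residues of $w$ generate $X/uX$. Then $w\,0^n\sim z\,w'$ for some $n$ and some word $w'$ spanning $X$.
\end{lemma}

\begin{proof}
For a word $v$ and a letter $x$, the formulas \eqref{eq:move} give
\begin{equation}\label{eq:rules}
v\,x\sim(u\,\partial v+t^{|v|}x)\,v,\qquad v\,0\sim0\,(t^{-1}v),\qquad x\,0^n\sim(ux)^n\,x.
\end{equation}
Write $w\to v$ if $w\,0^n\sim v\,v'$ for some $n$ and $v'$. Under this relation, we may delete any letter, by passing it under all the later ones. We may also insert a zero, at the cost of multiplying the later letters by $t^{-1}$. It follows that the relation is transitive, and that $w\to v$ implies $v_1\,w\,v_2\to v_1\,v\,(t^{-n}v_2)$ for some $n$.

\medskip\noindent\emph{Claim 1. Let $d$ be a word with span $X'$. Then $d\to y$ for every $y\in u^6X'$. Moreover, $d\to d'd''$, where $d'$ spans $uX'$ and $d''$ is obtained from $d$ by multiplying its letters by powers of $t$.}

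We have $x\to ux$. From $\sigma^{-2}(x,0)=(t^{-1}x,-t^{-2}ux)$, we get $x\to t^{-1}x$ and $x\to-t^{-2}ux$. Passing a zero under $(ux)^n$ gives $x\to(1-t^n)ux$. Hence, with $x'=ux$ and any $n\ge0$,
\[
x\to(x',x')\to(-t^{-2}ux',\ t^{-1}x')\to\bigl(-t^{-2}ux',\ t^{-3}u^2(1-t^n)x'\bigr)\to-t^{n-2}u^3x,
\]
where the last step applies $\sigma$. Therefore $x\to\pm t^ku^4x$ for both signs and all $k\in\Z$.

Write $y=u^6\sum_i\pm t^{k_i}d_{j_i}$ with $j_1\le j_2\le\cdots$. Replacing each $d_j$ by the required number of copies of $ud_j$, we reach a word whose $i$th letter is a power of $t$ times $ud_{j_i}$. Working from left to right, replace its $i$th letter by $\pm t^{k_i-i+1}u^5d_{j_i}$. A zero passing under the resulting word becomes $y$.

For the second assertion, take $j=1,\dots,|d|$ in turn. Insert a zero after the $j$th letter of $d$, and pass it under the first $j$ letters of $d$. It becomes a combination of $ud_1,\dots,ud_j$ whose coefficients are powers of $t$. These new letters form $d'$.

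\medskip\noindent\emph{Claim 2. Suppose that a word $v$ and a letter $y$ satisfy the hypothesis on residues made on $w$ and $z$. For every $b\ge2$, we have $v\,0^n\sim y'\,v'$ for some $n$, some $v'$ and some $y'\equiv y\pmod{u^bX}$.}

Append two zeros, and move a letter $x$ with the residue of $y$ to the front. The residues of the other letters $v_j$ include zero and generate $X/uX$. The braid $A_{1j}^{\pm1}$ fixes all residues and changes the first letter by $\pm u(v_j-x)$ modulo $u^2X$. This proves the case $b=2$.

Suppose the claim holds for $b$. First obtain $y_0v'$ with $y_0\equiv ty\pmod{u^2X}$. Then obtain from $v'$ a first letter $y_1\equiv(y_0-ty)/u\pmod{u^bX}$, which is possible because this letter has residue zero. The first letter of $\sigma^{-2}(y_0,y_1)$ is
\begin{equation}\label{eq:correct}
t^{-1}(y_0-uy_1),
\end{equation}
and it is congruent to $y$ modulo $u^{b+1}X$. This proves Claim 2.

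\medskip
Apply the second part of Claim 1 to $w$, and pass $d'$ over $d''$. We get $w\to v\,d$, where $v$ has the residues of $w$ and $d$ spans $uX$. Let $y$ be the first letter of $z$. By Claim 2, we replace $v$ by $y_0v'$ with $y_0\equiv ty\pmod{u^9X}$. By both parts of Claim 1, we then replace the rescaled word $d$ by $y_1d_1$, where $y_1=(y_0-ty)/u\in u^8X$ and $d_1$ again spans $uX$. Pass $y_1$ over $v'$ and apply $\sigma_1^{-2}$. By \eqref{eq:correct}, the first letter is now exactly $y$.

Repeat this on the rest of the word for the other letters of $z$. We obtain $w\to z\,v\,d$, where the residues of $v$ generate $X/uX$ and $d$ spans $uX$. So $v\,d$ spans $X$.
\end{proof}

The first half of the next proof determines the adjoint group of an Alexander quandle. For connected quandles, this was done by Clauwens \cite{Cl}.

\begin{lemma}\label{lem:compare}
Let $\Sigma$ be a generating subset of $X/uX$ containing zero, and let $Y\subset X$ be its preimage. Suppose that two words $w,w'$ over $X$ have the same image in $H$ and the same multiset of residues. Then $w\,z\sim w'z$ for some word $z$ over $Y$.
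\end{lemma}

\begin{proof}
Let $A$ be the group with generators $[y]$, $y\in Y$, and relations $[x][y]=[ux+ty][x]$. We first show that the natural map $A\to H\times\Z[\Sigma]$ is injective, where the second factor counts residues.

Let $W=X\rtimes\Z$ be the quotient of $H$ formed by the pairs $(n,p)$. The map $A\to W$ is onto, because $0\in Y$ and $Y$ generates $X$ additively. The group $W$ acts on $X$ by $(n,p)\cdot x=up+t^nx$, and its orbits are the residue classes. We have $g[y]g^{-1}=[g\cdot y]$ for $g\in A$. Hence $A$ is a central extension of $W$, and its abelianization is $\Z[\Sigma]$.

By the five-term exact sequence, the kernel of $A\to W\times\Z[\Sigma]$ is the image of $H_2(W)$. Since $t-1$ is injective on $X$, the Wang sequence shows that $H_2(X)=\bigwedge^2_{\Z}X$ maps onto $H_2(W)$. So this kernel is generated by the commutators $\chi(x,y)$ of lifts of elements $x,y\in X$. The function $\chi$ is biadditive, alternating and invariant under $t$. Thus, for the basis $e_i$ of $X$, the kernel is generated by the elements $\chi(e_i,t^ke_j)$ with $i<j$, or with $i=j$ and $k>0$. Their images in $H$ are
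\[
\bigl(0,\,0,\,u(t^{-k}E_{ij}-t^kE_{ji})\bigr),
\]
where $E_{ij}$ are the matrix units. These images are linearly independent over $\Z$, which proves the injectivity.

Now let $\mathcal W$ be the monoid of words over $X$ modulo $\sim$. We check the two Ore conditions for the submonoid of words $z$ over $Y$. First, $v\,z\sim z\,v'$ for some $v'$. Second, suppose that $z\,v\sim z\,v'$. Then $v$ and $v'$ have the same length and the same value of $\partial$. By \eqref{eq:rules}, passing $z$ under either of them gives the same word $z'$ over $Y$, so that $v\,z'\sim v'z'$. Hence we may invert this submonoid, and it suffices to prove that $w=w'$ in the monoid of right fractions.

The group $A$ maps to this monoid, where $g[x]g^{-1}=[g\cdot x]$ and $[x]A=A[x]$ for all $x\in X$. Therefore the set $A[x]$ depends only on the residue of $x$. After braiding $w'$ so that its residues are in the same order as those of $w$, we get $w'=gw$ for some $g\in A$. By the hypothesis, $g$ has trivial image in $H\times\Z[\Sigma]$. Thus $g=1$.
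\end{proof}

\section{Double Cosets as Circuits}

From now on, $N$ denotes a normal subgroup of $B$ contained in $K$.

\begin{definition}
A statement \emph{can be imposed} if it holds for every $N$ containing a suitable finite subset of $K$.
\end{definition}

Finitely many such statements can be imposed at once. Our aim is to impose $M\subset N$.

\begin{definition}
For $m,n\ge1$, a \emph{circuit} $g:m\to n$ is a double coset $B_{>n}\,g\,B_{>m}$ in $B/N$. To compose $h:l\to m$ with $g:m\to n$, choose representatives $h\in B_{m+q}$ and $g\in B_{m+p}$, where $p,q\ge0$, $m+q\ge l$ and $m+p\ge n$. Let $\theta_{p,q}\in B_{>m}$ pass the block of strands $m+1,\dots,m+q$ under the next $p$ strands. Then
\[
g\circ h:=g\,\theta_{p,q}\,h.
\]
\end{definition}

This kind of product goes back to Olshanski and Neretin, and for $B_\infty$ it was introduced by Gonzalez Pagotto \cite{GP}. Let us check that it is well defined. Increasing $q$ multiplies $\theta_{p,q}$ on the right by an element of $B_{>m+q}$, which commutes with $h$. Increasing $p$ multiplies it on the left by an element of $B_{>m+p}$, which commutes with $g$. A braid inside one of the two blocks slides through $\theta_{p,q}$, and it is then absorbed in the same way. The product is associative. Indeed, both bracketings of a triple product give the braid in which the strands left behind by each factor pass under the strands brought in by all later factors. We usually omit the sign $\circ$; a product of circuits always means their composite.

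The shift $g\mapsto1\otimes g$ is a functor, and $B_n$ acts by invertible circuits $n\to n$. We need four more circuits, which insert or delete a strand on the right or on the left:
\begin{align*}
\iota&:=1, & \iota'&:=\sigma_1^{-1}\cdots\sigma_n^{-1} &&\text{as circuits } n\to n+1,\\
\eps&:=1, & \eps'&:=\sigma_n^{-1}\cdots\sigma_1^{-1} &&\text{as circuits } n+1\to n.
\end{align*}
For every circuit $g$, they satisfy
\begin{equation}\label{eq:natural}
\eps\iota=1,\qquad \iota\eps=\eps\,\sigma_{n+1}^{-1}\,\iota,\qquad (1\otimes g)\iota'=\iota'g,\qquad \eps'(1\otimes g)=g\eps',
\end{equation}
where the second identity is between circuits $n+1\to n+1$. The first two identities are immediate from the definition. The last two hold because a braid slides past a strand that passes over, or under, all of its strands.

For $g:n\to n$, put $g\otimes1:=\delta^{-1}(1\otimes g)\delta$, where $\delta=\sigma_1^{-1}\cdots\sigma_n^{-1}\in B_{n+1}$. Define the \emph{zero circuit} $o:1\to1$ by $o:=\sigma_1^{-1}=\eps\iota'=\eps'\iota$. From \eqref{eq:natural}, we obtain
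\begin{equation}\label{eq:zero}
(g\otimes1)\iota=\iota g,\qquad\text{and}\qquad h\,o=o\,h=o\quad\text{for all }h:1\to1.
\end{equation}

\begin{definition}
Let $g:m\to n$, and apply a representative of $g$ to the word $(e_1,\dots,e_m,0,\dots,0)$ over $\Lambda^m$. The first $n$ letters of the result are the rows of the upper left $n\times m$ corner of $\beta(g)$. We call this corner the \emph{transfer} $T(g)$. The remaining letters form the \emph{tail} of $g$. The circuit is \emph{admissible} if its tail is a word over $X:=u\Lambda^m$ whose residues in $X/uX$ are among $0,\pm ue_1,\dots,\pm ue_m$. It is \emph{full} if, in addition, the tail spans $X$.
\end{definition}

The tail is well defined up to $\sim$ and appended zeros. We have $T(gh)=T(g)T(h)$. The tail of $gh$ is the tail of $g$, with each letter multiplied by $T(h)$, followed by $t^{-p}$ times the tail of $h$. Modulo $u$, the transfer of an admissible circuit is the matrix of an injection. It follows that admissible circuits are closed under composition and under the shift. They include $B_n$, $\iota$ and $\iota'$.

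\begin{lemma}\label{lem:unique}
Let $e:m\to m$ be a full circuit with scalar transfer. Let $g,g':m\to n$ be admissible circuits with $T(g)=T(g')$. Then, for some $k$, the equality $ge^k=g'e^k$ can be imposed.
\end{lemma}

\begin{proof}
Choose the tails $w,w'$ of $g,g'$ to have the same length. The two output words lie in one orbit and have the same first $n$ letters. Hence $\partial w=\partial w'$ and $Q(w)=Q(w')$. If the residue $\pm ue_i$ occurs $n_i^\pm$ times in $w$, then
\[
u^{-1}\partial w\equiv\sum_i(n_i^+-n_i^-)e_i,\qquad (u\overline u)^{-1}Q(w)\equiv\diag(n_i^++n_i^-)\pmod u.
\]
Thus $w$ and $w'$ have the same multiset of residues. By Lemma \ref{lem:compare}, we have $w\,z\sim w'z$, where every nonzero residue of $z$ occurs in the tail of $e$.

Take $k>|z|$ and put $\mu:=T(e)$, so that $\mu\equiv1\pmod u$. The tails of $ge^k$ and $g'e^k$ are $(\mu^kw)\,v$ and $(\mu^kw')\,v$. Here $v$ spans $X$, and it contains each residue of the tail of $e$ at least $k$ times. By Lemma \ref{lem:extract}, we may replace $v$ by a word beginning with $\mu^kz$. Therefore the two tails are equivalent after appending zeros. In other words, $ge^k$ and $g'e^k$ have representatives $b$ and $b'$ whose Burau matrices have the same first $m$ columns.

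Put $f:=b^{-1}b'$, and choose $L\ge m$ with $f\in B_L$. The matrix $\beta(f)$ fixes $e_1,\dots,e_m$. It therefore preserves
\[
\{x:\langle x,e_i\rangle=0\text{ for all }i\le m\}=\{x:x_1=\dots=x_m=0\}.
\]
So $\beta_L(f)=I_m\oplus f_0$, where $f_0$ preserves $\partial$. Let $\eta\in B_{>m}$ pass the strands $m+1,\dots,2m$ under the next $L-m$ strands. By the first rule in \eqref{eq:rules}, the braid $f':=\eta(1_m\otimes f)\eta^{-1}\in B_{>m}$ has the same Burau matrix as $f$. The desired equality holds as soon as $N$ contains $f^{-1}f'\in K$.
\end{proof}

Next, we construct circuits with prescribed transfer. Put $\nu:=t-1+t^{-1}$. The following three braids define admissible circuits $1\to1$, as a direct computation from \eqref{eq:move} shows:
\[
\begin{array}{lll}
\text{braid}&\text{transfer}&\text{tail}\\ \hline
c:=\sigma_1^{-2}&t^{-1}&(-t^{-2}u)\\
a_1:=\sigma_1^2&t\nu&(u)\\
a_2:=\sigma_1^3\sigma_2^2\sigma_1^{-3}\quad&1-tu\nu^2\quad&(-u^2\nu,\ t^{-2}u\nu).
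\end{array}
\]
Until the end of Section 6, fix $a\in\{a_1,a_2\}$, and put
\[
\lambda:=t^{-1}T(a),\qquad \mu:=\lambda^2,\qquad R:=\Lambda[\lambda^{-1}].
\]
Thus $\lambda=t-1+t^{-1}$, or $\lambda=t^{-1}-u\nu^2=t^3+\dots-t^{-2}$. In both cases $\lambda\equiv1+u^2\pmod{u^3}$, so that $R/u^kR=\Lambda/u^k\Lambda$. The extreme coefficients of $\lambda$ show that $t$ and $t^{-1}$ are integral over $\Z[\lambda]$. Hence $R$ is a finitely generated $\Z[\lambda^{\pm1}]$-module.

\begin{lemma}\label{lem:exist}
Suppose that $C\in\Mat_r(\Lambda)$ is congruent modulo $u^3$ to $\diag(\lambda^{k_1},\dots,\lambda^{k_r})$, where all $k_j\ge2$. Then $C$ is the transfer of a full circuit.
\end{lemma}

\begin{proof}
The braid $\pi_j:=\sigma_{r-1}^{-1}\cdots\sigma_j^{-1}$ passes the $j$th letter of $(x_1,\dots,x_r)$ under the later ones. That letter becomes
\[
\tilde x_j\in t^{j-r}x_j+\sum_{i>j}u\Lambda x_i.
\]
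For $e\in\{a,c\}$, consider the admissible circuit $e^{(j)}:=\pi_j^{-1}(1_{r-1}\otimes e)\pi_j$. It adds $(T(e)-1)t^{r-j}\tilde x_j$ to $x_j$ and fixes the other $x_i$. Thus
\[
T(e^{(j)})=1+(T(e)-1)\Pi_j,
\]
where $\Pi_j$ is an idempotent congruent to $E_{jj}$ modulo $u$. These transfers are trivial modulo $u$ and diagonal modulo $u^2$, so they commute modulo $u^3$.

Let $g$ be the circuit that first performs $c^{(1)},\dots,c^{(r)}$ in this order, and then performs $k_j$ copies of $a^{(j)}$ and $k_j-2$ copies of $c^{(j)}$ for each $j$. The first $r$ factors contribute unit multiples of $u\tilde e_1,\dots,u\tilde e_r$ to the tail, so $g$ is full. A final round $c^{(1)},\dots,c^{(r)}$ would give a transfer $C'\equiv C\pmod{u^3}$. Write the $j$th row of $C-C'$ as $-t^{r-j-1}uy_j$, with $y_j\in uX$.

By Lemma \ref{lem:extract}, we may assume that the tail of $g$ is $y_1\cdots y_r\,w'$, where $w'$ spans $X$. We perform the final round with the letters $y_j$ in place of new zeros. That is, for $j=1,\dots,r$ in turn, we apply the braid $\pi_j^{-1}\sigma_r^{-2}\pi_j$, and we then pass the letter in position $r+1$ under the rest of the tail. That letter has residue $-ue_j$. By \eqref{eq:correct}, the $j$th letter differs by $-t^{r-j-1}uy_j$ from the one that $c^{(j)}$ would give, and the later steps do not involve it. The resulting circuit is full and has transfer $C$.
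\end{proof}

For each $r$, choose a full circuit $D_r:r\to r$ with transfer $\mu I_r$. For $r=1$, take $D:=D_1:=a^2c^2$. We now invert these circuits.

Call $g:m\to n$ \emph{compatible} if $D_n\,g\,D_m^k=gD_m^{k+1}$ for some $k$. Composites of compatible circuits are compatible. A \emph{fraction} is a symbol $gD_m^{-k}$ with $g$ compatible and $k\ge0$. It is identified with $g'D_m^{-k'}$ if $gD_m^{k'+j}=g'D_m^{k+j}$ for some $j$. Fractions are composed by composing the numerators and adding the exponents, which is well defined by compatibility. They form a category, and $T$ extends to it with values in matrices over $R$. A fraction is \emph{admissible} if it has an admissible numerator. Lemma \ref{lem:unique} gives the following principle at once.

\begin{corollary}\label{cor:impose}
Given finitely many admissible circuits, it can be imposed that they are compatible. Any finite set of equations between admissible fractions can be imposed, provided that the equations hold for the transfers.
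\end{corollary}

Let $G_r$ be the group of those $C\in\GL(r,R)$ for which $\mu^kC$ and $\mu^kC^{-1}$ are transfers of admissible circuits for some $k$. A \emph{lift} of $C$ is an admissible fraction with transfer $C$. By Corollary \ref{cor:impose}, it can be imposed that a given element of $G_r$ has an invertible lift.

Modulo $u$, the elements of $G_r$ are permutation matrices. The group $G_r$ contains $\beta_r(B_r)$. By Lemma \ref{lem:exist}, it contains every invertible matrix that is congruent modulo $u^3$ to a diagonal matrix of powers of $\lambda$. Using the shift, we deduce that $1\oplus G_r\subset G_{r+1}$. Finally, $t\in G_1$, because $t^{-1}=T(c)$ and $t=\lambda^{-1}T(a)$.

\section{Circuits with Zero Transfer}

For circuits $f,f':1\to n$, write $f\approx f'$ if $fD^k=f'D^{k'}$ for some $k,k'$. This is an equivalence relation, and it is preserved by composition on the left with any circuit. Call two vectors \emph{proportional} if one is a power of $\mu$ times the other. The goal of this section is to impose $g\approx o$ for all circuits $g:1\to1$ with zero transfer.

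We begin with a fixed number of strands. Step 1 below uses diagonal matrices to deduce infinitely many relations from finitely many, as in Abels' example \cite{Ab}. Step 2 uses the Whitehead--Vaserstein identity.

\begin{lemma}\label{lem:local}
Let $\mathcal S$ be a finite set of admissible circuits $r\to r$ with transfers in $G_r$. The following can be imposed: if $f$ and $f'$ are products of elements of $\mathcal S$, and $T(f)e_1$ is proportional to $T(f')e_1$, then $f\iota^{r-1}\approx f'\iota^{r-1}$.
\end{lemma}

\begin{proof}
We may assume that $D_r\in\mathcal S$. We work in the group $\mathcal A$ of invertible fractions $2r+2\to2r+2$. Write the vectors of $R^{2r+2}$ as $(\xi,\eta,y,x)$, where $\xi,\eta\in R$ and $(y,x)\in V:=R^r\oplus R^r$. Let $F$ be the free group on $\mathcal S$. After imposing invertibility, we map $F$ to $\mathcal A$ by $s\mapsto1_{r+2}\otimes s$, so that the transfers act on $x$ only. Below, we name finitely many further elements of $G_{2r+2}$, and we use the same names for chosen lifts in $\mathcal A$. We apply Corollary \ref{cor:impose} finitely many times.

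\medskip\noindent\emph{Step 1: translations.} Let $d$ multiply $\xi$ by $\lambda$, and let $d'$ multiply the component in $V$ by $\lambda$. Let $p$ add $u^3\xi$ to $\eta$. Let $v$ run over a finite set generating $V$ over $\Z[\lambda^{\pm1}]$, and let $q_v$ and $z_v$ add $u^3\eta v$ and $u^6\xi v$, respectively, to the component in $V$. Impose
\[
z_v=[q_v,p],\qquad [z_v,p]=[z_v,q_w]=[z_v,dd']=[d,d']=[d',p]=[d,q_v]=1
\]
for all $v,w$ in this set. Then $d^nz_vd^{-n}=d'^{-n}z_vd'^n$. The left side commutes with $q_w$, and the right side commutes with $p$, so this element commutes with $z_w$. Hence the elements $d^nz_vd^{-n}$ generate an abelian group $\mathcal T$.

This group is a finitely generated module over $\Z[d^{\pm1}]$. The transfer maps it onto the group of all maps that add $u^6\xi v$, $v\in V$, to the component in $V$. The latter module is finitely presented, since $\Z[d^{\pm1}]$ is Noetherian. Thus we can impose that $T$ is injective on $\mathcal T$.

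Suppose that $g$ is a lift of a matrix of the form $I_2\oplus C$. Then we can impose that $g$ normalizes $\mathcal T$. Indeed, it suffices that $g$ commutes with $d$, and that the finitely many elements $g^{\pm1}z_vg^{\mp1}$ lie in $\mathcal T$. We impose this for the generators of $F$.

\medskip\noindent\emph{Step 2: a congruence subgroup.} Choose an admissible fraction $\omega:1\to2r+2$ with transfer $(u^3,0,0,e_1)$. It is obtained from $\iota'^{\,r+2}\iota^{r-1}$ by composing with lifts of $t^{r+2}\in G_1$ and of an elementary matrix. Let $\mathcal B\subset\mathcal A$ be the group of elements that normalize $\mathcal T$ and preserve the orbit $\mathcal T\omega$.

Let $F_0$ be the kernel of $F\to\GL(r,R/u^{18}R)$. The group $F/F_0$ is finitely generated and virtually nilpotent, because its image modulo $u$ is finite. It is therefore finitely presented, and $F_0$ is the normal closure of finitely many elements $g_i$. We claim that $F_0\subset\mathcal B$ can be imposed.

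Let $d''$ multiply $y$ by $\lambda$, and let $h_i$ act on $y$ by the matrix $T(g_i)$. Let $U(\Phi)$ add $\Phi x$ to $y$, and let $L(\Phi)$ add $\Phi y$ to $x$. Let $\mathcal N\subset\mathcal A$ be generated by $d''$, the $h_i$, and the elements $U(\Phi)$ and $L(\Phi)$, where $\Phi$ runs over a finite set generating $u^9\Mat_r(R)$ over $\Z[\lambda^{\pm1}]$. Conjugation by $d''$ shows that $T(\mathcal N)$ contains the matrices $U(\Phi)$ and $L(\Phi)$ for all $\Phi\in u^9\Mat_r(R)$. So $T(\mathcal N)$ is normalized by $T(F)$. Since $\mathcal N$ and $F$ are finitely generated, we can impose that $F$ normalizes $\mathcal N$.

For an invertible matrix $C=1+u^9\Phi$ with $\Phi\in u^9\Mat_r(R)$, we have
\[
U(-u^9C^{-1})\,L(\Phi)\,U(u^9)\,L(-C^{-1}\Phi):\ (y,x)\mapsto(C^{-1}y,\ Cx).
\]
Taking $C=T(g_i)$ and multiplying by $h_i$, we see that $g_i\in\mathcal N$ can be imposed. Then $F_0\subset\mathcal N$. Finally, each generator of $\mathcal N$ moves the vector $T(\omega)$ by an element of $u^9V$, as some element of $\mathcal T$ does. So we can impose $\mathcal N\subset\mathcal B$, which proves the claim.

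\medskip\noindent\emph{Step 3: the stabilizer.} Let $F_1\subset F$ be the stabilizer of $e_1\in R^r$. Every subgroup of $F/F_0$ is finitely generated. Hence $F_1$ is generated by $F_1\cap F_0$ and finitely many other elements. Impose that the latter fix $\omega$. Then $F_1\subset\mathcal B$. For $g\in F_1$, we thus have $g\omega=z\omega$ with $z\in\mathcal T$. Comparing transfers gives $T(z)=1$, so $z=1$ by Step 1. Therefore $F_1$ fixes $\omega$.

Now suppose that $T(f)e_1=\mu^kT(f')e_1$, where we may assume $k\ge0$. Let $\omega_0$ be the numerator of $\omega$. We have shown that
\[
(1_{r+2}\otimes f)\,\omega_0\approx(1_{r+2}\otimes f'D_r^k)\,\omega_0.
\]
Put $\omega_1:=\eps'^{\,r+2}\omega_0$. By \eqref{eq:natural}, we get $f\omega_1\approx f'D_r^k\omega_1$. The circuit $\omega_1$ is admissible, since each deleted letter enters the tail with residue $-u$. Its transfer is proportional to $e_1$. It remains to impose $\omega_1\approx\iota^{r-1}\approx D_r\iota^{r-1}$.
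\end{proof}

\begin{lemma}\label{lem:orbit}
There is a finitely generated subgroup of $G_3$ whose orbit of $e_1$ contains the vectors $(y,t^{-1},0)$ and $(z,u^3,0)$ for all $y\in uR$ and $z\in1+uR$.
\end{lemma}

\begin{proof}
We first show that $G_2$ can take any such pair $(y,z)$ to $(0,1)$ modulo $u^6$. A power of $\beta(\sigma_1^2)$ makes $y\equiv0\pmod{u^2}$. The commutator of $\beta(\sigma_1^2)$ with $\diag(1,t)$ is $1\pm u^2(E_{12}-E_{21})$ modulo $u^3$, and a power of it makes $y\equiv0\pmod{u^3}$. Next, some $\diag(1,t^i\lambda^j)$ makes $z\equiv1\pmod{u^3}$. We finish with the matrices
\[
1+u^3f\begin{pmatrix}-1&1\\-1&1\end{pmatrix},\qquad 1+u^3fE_{12},\qquad f\in R.
\]
The image of $G_2$ modulo $u^6$ lies in a finitely generated virtually nilpotent group. So it is generated by the images of finitely many elements $C_i\in G_2$.

Take the group generated by $\beta_3(B_3)$, $\diag(1,1,t)$, $\diag(\lambda,1,1)$, the matrices $1\oplus C_i$, and the matrices $1+u^3fE_{ij}$ with $f\in R$ and $(i,j)\in\{(1,3),(2,1),(3,1)\}$. Conjugation by $\diag(\lambda,1,1)$ shows that finitely many $f$ suffice. The orbit of $e_1$ contains $(0,0,1)$, hence $(p,0,1)$ for $p:=t^{-1}u^3$. By the first paragraph, it then contains every $(p,y,z)$. If $z$ is a unit, it contains $(0,y,z)$ as well. The lemma follows from
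\[
(0,y,t^{-2})\sim(ty,t^{-1},0),\qquad (p,-t^{-1}up,z)\sim(0,up+tz,p)\sim(u^4+t^2z,u^3,0).\qedhere
\]
\end{proof}

Let $\mathcal S_3$ consist of the circuits $\sigma_1^{-1}$, $(D\otimes1)\otimes1$ and $(1\otimes D)\otimes1$, together with admissible circuits whose transfers are, up to powers of $\mu$, the generators in Lemma \ref{lem:orbit} and their inverses. For the rest of this section, we impose the conclusion of Lemma \ref{lem:local} for $r=4$ and
\[
\mathcal S:=\{1\otimes s,\ s\otimes1: s\in\mathcal S_3\}\cup\{\sigma_1^{\pm1},\ \sigma_3^{-1}\}.
\]

\begin{definition}
A \emph{splitter} is a circuit $S:1\to2$ such that $\iota S=f\iota^2$ for some product $f$ of elements of $\mathcal S_3$. It has \emph{type I} if $T(S)$ is proportional to $(y,t^{-1})$ with $y\in uR$, and \emph{type II} if $T(S)$ is proportional to $(z,u^3)$ with $z\in1+uR$.
\end{definition}

For example, $\iota'$ is a splitter of type I with $y=0$. If $S$ is a splitter, then so are $SD$ and $(1\otimes D)S$, by \eqref{eq:zero}.

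\begin{lemma}\label{lem:splitter}
\leavevmode
\begin{description}
\item[(a)] Each of the vectors $(y,t^{-1})$ and $(z,u^3)$ is proportional to the transfer of an admissible splitter.
\item[(b)] Two splitters with proportional transfers are related by $\approx$. The same holds for two circuits of the form $\sigma_1^e(1\otimes S_2)S_1$, where $S_1,S_2$ are splitters and $e\in\Z$.
\end{description}
\end{lemma}

\begin{proof}
(a) By Lemma \ref{lem:orbit}, there is a product $f$ of elements of $\mathcal S_3$ such that $T(f)e_1$ is proportional to the given vector followed by a zero. The circuits $\iota f\iota^2=(f\otimes1)\iota^3$ and $\sigma_3^{-1}\iota f\iota^2$ have the same nonzero transfer. By Lemma \ref{lem:local}, they become equal after composing both with some $D^j$. Applying $\eps$ and using \eqref{eq:natural}, we obtain
\[
\iota\eps f\iota^2D^j=f\iota^2D^j=f\,((D\otimes1)\otimes1)^j\,\iota^2.
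\]
Thus $\eps f\iota^2D^j$ is a splitter. It is admissible because the deleted letter is zero.

(b) If $\iota S_i=f_i\iota^2$, then
\[
\iota^2S_1=(f_1\otimes1)\iota^3,\qquad \iota\,\sigma_1^e(1\otimes S_2)S_1=\sigma_1^e(1\otimes f_2)(f_1\otimes1)\iota^3.
\]
Apply Lemma \ref{lem:local}, and cancel the factors $\iota$ on the left by means of $\eps$.
\end{proof}

Splitters let us pass from a bounded number of strands to an arbitrary number.

\begin{theorem}\label{thm:zero}
The following can be imposed: for every circuit $g:1\to1$ with $T(g)=0$, there is an integer $k$ such that $gD^k=o$.
\end{theorem}

\begin{proof}
For splitters $S_1,\dots,S_n$, put
\[
C(S_1,\dots,S_n):=(1_{n-1}\otimes S_n)\cdots(1\otimes S_2)\,S_1:\ 1\to n+1.
\]
We call this an \emph{open chain} of length $n$ if all $S_i$ have type I. We call it a \emph{closed chain} if $S_n$ has type II and the others have type I.

\medskip\noindent\emph{Claim 1. For every open chain $C$ of length $n\ge0$ and every $k\ge0$, there is an open chain $C'$ of length $n$ with $C\approx(1_n\otimes D^k)C'$.}

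For $n=0$, the claim says that $1\approx D^k$. Otherwise, write $C=(1_{n-1}\otimes S)C_0$, where $T(S)$ is proportional to $(y,t^{-1})$. By Lemma \ref{lem:splitter}, we have $SD^j=(1\otimes D^k)S'$ for some $j$ and some splitter $S'$ with transfer proportional to $(\mu^ky,t^{-1})$. By induction, $C_0\approx(1_{n-1}\otimes D^j)C_0'$. Take $C':=(1_{n-1}\otimes S')C_0'$.

\medskip\noindent\emph{Claim 2. Let $C$ be a closed chain of length $m\ge2$, and suppose that the permutation of $b\in B_m$ fixes $m$. Then $bC\approx C'$ for some closed chain $C'$ of length $m$.}

It suffices to treat the generators $b=\sigma_i^e$, where $e=\pm1$ for $i\le m-2$, and $e=\pm2$ for $i=m-1$. Write
\[
C=C_+\,\bigl(1_{i-1}\otimes C(S_i,S_{i+1})\bigr)\,C_-,
\]
where $C_-$ is an open chain of length $i-1$. The braid $b$ commutes past $C_+$. Up to proportionality, the transfers of the open, respectively closed, chains of length two are exactly the vectors
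\[
(y,y',t^{-2}),\qquad\text{respectively}\qquad(y,z,t^{-1}u^3),
\]
with $y,y'\in uR$ and $z\in1+uR$. The first set is invariant under $\sigma_1^{\pm1}$, and the second under $\sigma_1^{\pm2}$. By Lemma \ref{lem:splitter}, we get
\[
\sigma_1^e\,C(S_i,S_{i+1})\,D^j=C(S_i',S_{i+1}')
\]
for some $j$ and some splitters of the same types as before. Now apply Claim 1 to $C_-$ and $j$.

\medskip
Fix an admissible splitter $S_0$ with transfer proportional to $(1,u^3)$. The circuit $\eps S_0$ is admissible, and its transfer is a power of $\mu$. We impose $\eps S_0\approx1$.

Let $g\in B_m$ satisfy $\beta(g)_{11}=0$. Setting $t=1$ shows that the permutation of $g$ moves $1$. After multiplying $g$ on the left by an element of $B_{>1}\cap B_m$, we have $g=b\pi$, where $\pi=\sigma_{m-1}^{-1}\cdots\sigma_1^{-1}$ and the permutation of $b$ fixes $m$. As a circuit $1\to m$, the braid $\pi$ is the open chain $C(\iota',\dots,\iota')$. By Claim 2,
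\[
b\,(1_{m-1}\otimes S_0)\,\pi\approx C(S_1,\dots,S_m)
\]
for some closed chain. The first entry of the transfer is zero, so $S_1\approx\iota'$ by Lemma \ref{lem:splitter}. Apply $\eps^m$ to both sides. The right side becomes $\eps S_1\approx\eps\iota'=o$. By \eqref{eq:natural}, the left side becomes
\[
\eps^{m-1}\,b\,(1_{m-1}\otimes\eps S_0)\,\pi=\eps^{m-1}\,b\,\pi\,(\eps S_0)=g\circ(\eps S_0)\approx g.
\]
Thus $g\approx o$, and \eqref{eq:zero} finishes the proof.
\end{proof}

\section{Proof of Theorem 1.1}

Call a circuit $g:1\to1$ \emph{good} if a representative of it satisfies $[g\sigma_0g^{-1},\tau]\in N$. This does not depend on the representative, because $B_{>1}$ commutes with $\sigma_0$ and $\tau$. The zero circuit is good, because $\gamma$ commutes with $\tau$. The next lemma explains our choice of $a_1$ and $a_2$.

\begin{lemma}\label{lem:patch}
If $g\circ c$ is good, then $g$ is good. If $g\circ a_1$ and $g\circ a_2$ are both good, then $g$ is good.
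\end{lemma}

\begin{proof}
In this proof, products without $\circ$ are products of braids. Choose a representative $g\in B_{1+p}$, and put $\theta:=\theta_{p,2}$. Let $\Omega$ be the centralizer modulo $N$ of $(g\theta)^{-1}\tau(g\theta)$. For $h\in B_3$, the circuit $g\circ h$ is good if and only if $h\sigma_0h^{-1}\in\Omega$. So we must show that $\sigma_0\in\Omega$. We have $\gamma\in\Omega$, since $g\circ o=o$. We also have $\sigma_2\in\Omega$, since $\theta\sigma_2\theta^{-1}=\sigma_{p+2}$ commutes with $g$ and $\tau$.

If $g\circ c$ is good, then $\Omega$ contains $\sigma_1^{-1}\gamma\sigma_1$ as well as $\gamma=\sigma_1^{-1}\sigma_0\sigma_1$. These two elements generate $\langle\sigma_0,\sigma_1\rangle$, because $\gamma$ and $\sigma_0$ do. This proves the first assertion.

If $g\circ a_1$ is good, then $\Omega$ contains $\sigma_1^2\sigma_0\sigma_1^{-2}=\sigma_1^3\gamma\sigma_1^{-3}$. The element $\sigma_2^{-1}\gamma\sigma_2\in\Omega$ commutes with $\sigma_1$ and conjugates $\gamma$ to $\sigma_2$. Hence $\Omega$ contains $\sigma_1^3\sigma_2\sigma_1^{-3}$, whose square is $a_2$. If $g\circ a_2$ is good too, then $a_2\sigma_0a_2^{-1}\in\Omega$, and so $\sigma_0\in\Omega$.
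\end{proof}

\begin{lemma}\label{lem:finite}
The inclusion $M\subset N$ can be imposed.
\end{lemma}

\begin{proof}
Impose Theorem \ref{thm:zero} for both $a=a_1$ and $a=a_2$. The circuit $c$ is full. By Lemma \ref{lem:unique}, we can therefore impose $xyc^j=yxc^j$ for all $x,y\in\{a_1,a_2,c\}$ and some $j$. Taking $y=c$, we see that $c$ can be moved past any product of these circuits that is followed by a high enough power of $c$. Thus we can bring $c^j$ behind any two adjacent factors and exchange them. It follows that, if two products $w,w'$ differ only in the order of their factors, then $wc^l=w'c^l$ for large $l$.

Let $T(g)=0$, and choose $k$ such that $g(a_i^2c^2)^k=o$ for $i=1,2$. Let $w$ be any product of $4k$ factors from $\{a_1,a_2\}$. Some $a_i$ occurs at least $2k$ times in $w$. For large $l$, we thus have $wc^l=(a_i^2c^2)^kw'$ for some circuit $w'$, and $gwc^l=o$ by \eqref{eq:zero}. By the first part of Lemma \ref{lem:patch}, $gw$ is good. By the second part and descending induction on the length, $gw$ is also good for every shorter product $w$. In particular, $g$ is good.
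\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Part (a) is Theorem \ref{thm:center}. For (b), we first show that $M$ is finitely normally generated. By Lemma \ref{lem:finite}, there is a finitely normally generated subgroup $N_0$ of $B$ with $M\subset N_0\subset K$. Put $N_1:=[N_0,P]$ and $N_2:=[N_1,P]$. By Theorem \ref{thm:center}, we have $N_2\subset M$.

In any quotient of $B$, an element of $B_m$ that commutes with $P\cap B_{m+1}$ commutes with $P$, since it commutes with $B_{>m}$. Hence $N_1$ and $N_2$ are finitely normally generated as well. The groups $N_0/N_1$ and $N_1/N_2$ are then finitely generated modules over the infinite symmetric group $B/P$. Each of their elements is fixed by the pointwise stabilizer of some set $\{1,\dots,m\}$.

Every submodule of such a module is finitely generated. Indeed, the module is a quotient of a finite sum of permutation modules on the injections $\{1,\dots,m\}\to\mathbb N$. A submodule of this sum determines a sub-FI-module of a finitely generated free FI-module, by restricting to injections into $\{1,\dots,n\}$ for each $n$. By \cite[Theorem A]{CEFN}, every sub-FI-module of a finitely generated FI-module over $\Z$ is finitely generated. Applying this to the image of $M$ in $N_0/N_1$ and to $(M\cap N_1)/N_2$, we conclude that $M$ is the normal closure of finitely many Moody commutators $\kappa_1,\dots,\kappa_s$.

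Let $\kappa$ be the product of shifts of $\kappa_1,\dots,\kappa_s$ to disjoint blocks of strands. We work modulo the normal closure of $\kappa$. After conjugating $\kappa$, we may assume that the block of a given $\kappa_i$ comes last and starts at the strand $n+1$. This copy of $\kappa_i$ is then equal to an element of $B_n$, so it commutes with $B_{>n}$. Shifting back shows that $\kappa_i$ is central. Thus $M$ is central.

Finally, consider a Moody commutator $[x,\tau]$, where $x=g\sigma_0g^{-1}$ and $g\in B_n$. Put
\[
x':=\sigma_n^{-1}\cdots\sigma_1^{-1}\,\sigma_0\,\sigma_1\cdots\sigma_n.
\]
This is a conjugate of $\gamma$ under $B_{>1}$. So it commutes with $\tau$ and satisfies the braid relation with $\sigma_0$. It also commutes with $g$, and hence it satisfies the braid relation with $x$. Therefore $x$ and $x'$ are conjugate in $\langle x,x'\rangle$. On this group, $y\mapsto[y,\tau]$ is a homomorphism to the center. We conclude that $[x,\tau]=[x',\tau]=1$. Hence $M$ is the normal closure of $\kappa$.
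\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
If $\varphi(\kappa)=1$, then $\varphi(K)$ lies in the second center of $\varphi(P)$, which is trivial. The converse holds because $\kappa\in K$.
\end{proof}

The group $B/M$ is related to the Burau image much as the Steinberg group of a ring is related to the elementary group, with $K/M$ in the role of $K_2$. Since $K_2(\Lambda)$ is finite, this analogy suggests the following.

\begin{conjecture}
The abelian group $K/M$ is finitely generated as a $B$-module. Equivalently, by Theorem \ref{thm:main}, the kernel $K$ is finitely normally generated in $B$.
\end{conjecture}

\begin{remark}
Identities between circuits cannot by themselves settle this conjecture. A central element of $B/M$ equals all of its shifts, so it lies in the image of every $B_{>n}$ and is absorbed by every double coset.
\end{remark}

\end{document}
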